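\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal R_\theta^d}
\newcommand{\ot}{\overline{\otimes}}

\begin{document}
\title[Noncommutative decoupling and local smoothing]{Noncommutative decoupling and sharp local smoothing estimates on quantum Euclidean spaces of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local smoothing for the wave equation on $d$-dimensional quantum Euclidean spaces, with the optimal gain of almost $1/p$ derivatives, for all $d\geq2$ and $p\geq 2(d+1)/(d-1)$. This was previously known only for $d=2$. The result follows from operator-valued $\ell_p$ decoupling inequalities for the paraboloid and the cone. We derive these from a noncommutative X-ray estimate, without any multilinear inequality. As applications, we obtain a noncommutative maximal inequality for Stein's spherical means and sharp Bochner--Riesz estimates on quantum tori in the Stein--Tomas range.
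\end{abstract}
\maketitle

\section{Introduction}

In 1991, Sogge \cite{Sog} found that solutions of the wave equation are more regular in $L_p$, $p>2$, after an integration in time than at a fixed time. He conjectured that on $\R^d$ one gains any number of derivatives below $1/p$ when $p\geq 2d/(d-1)$. Mockenhaupt, Seeger and Sogge \cite{MSS} obtained half of the expected gain in the plane. Wolff \cite{Wo} reached the full gain for large $p$ by introducing what is now called decoupling, and Bourgain and Demeter \cite{BD} carried his approach to its natural limit,
\[
 p\geq p_d:=\frac{2(d+1)}{d-1}.
\]
Guth, Wang and Zhang \cite{GWZ} settled the planar conjecture. A recent preprint of OpenAI \cite{OAI} gives a proof in all dimensions; see \cite{Wang} for an exposition.

The noncommutative theory has so far been planar. Hong, Lai and Wang \cite{HLW} extended the estimate of \cite{MSS} to operator-valued functions on $\R^2$ and to the generalized Moyal planes, and they asked for noncommutative analogues of \cite{Wo,BD,GWZ}. Lai and Liu \cite{LL} then obtained the full planar range by adapting the energy method of \cite{OAI} to an operator-valued $L_4$ estimate. In higher dimensions, Li, Li, Liu and Wu \cite{LLLW} stated operator-valued local smoothing as a hypothesis and derived maximal inequalities from it. To our knowledge, no sharp estimate of this kind has been proved for any $d\geq3$ and $2<p<\infty$. In this paper we prove it in all dimensions for $p\geq p_d$.

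Let $\theta$ be a real antisymmetric $d\times d$ matrix, and let $\Q$ be the associated quantum Euclidean space, with Laplacian $\Delta_\theta$ (see Section \ref{S2}). For Schwartz data $x_0,x_1\in\mathcal S(\Q)$, consider
\begin{equation}\label{wave}
 (\partial_{tt}-\Delta_\theta)u=0,\qquad u(0)=x_0,\qquad \partial_tu(0)=x_1 .
\end{equation}
For $p\geq2$ put $s_p=(d-1)(\frac12-\frac1p)$. This is the number of derivatives needed for the $L_p$ estimate at a fixed time \cite[Proposition 1.1]{HLW}. Set
\[
 \kappa_d(p)=\begin{cases} s_p/2,& 2\leq p<p_d,\\[3pt] 1/p,& p_d\leq p<\infty.\end{cases}
\]
Our first main result is the following.

\begin{theorem}\label{main}
Let $d\geq2$, $2<p<\infty$ and $\kappa<\kappa_d(p)$. For every $\theta$, the solution of \eqref{wave} satisfies
\begin{equation}\label{loc}
 \|u\|_{L_p(L_\infty([1,2])\ot\Q)}\leq C_{d,p,\kappa}\big(\|x_0\|_{L_{p,s_p-\kappa}(\Q)}+\|x_1\|_{L_{p,s_p-\kappa-1}(\Q)}\big).
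\end{equation}
If $\kappa>1/p$, then \eqref{loc} fails for every $\theta$. Thus $\kappa_d(p)$ is optimal for $p\geq p_d$.
\end{theorem}

For example, on $\mathcal R^3_\theta$ we obtain the optimal gain for all $p\geq4$. The estimate \eqref{loc} is transferred from an operator-valued one. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and write $\N_k=L_\infty(\R^k)\ot\M$.

\begin{theorem}\label{opval}
Let $d,p,\kappa$ be as in Theorem \ref{main}. For $f,g\in\mathcal S(\R^d)\otimes\mathcal S(\M)$, the function $u(t)=\cos(t|D|)f+|D|^{-1}\sin(t|D|)g$ satisfies
\[
 \|u\|_{L_p(L_\infty([1,2])\ot\N_d)}\leq C_{d,p,\kappa}\big(\|f\|_{L_{p,s_p-\kappa}(\N_d)}+\|g\|_{L_{p,s_p-\kappa-1}(\N_d)}\big).
\]
\end{theorem}

\begin{remark}
For $d=2$, these estimates contain \cite[Theorems 1.2 and 1.3]{HLW} and improve them for $p>4$. They are contained in \cite{LL}, which is stronger for $2<p<6$. The new cases are therefore $d\geq3$. Proposition \ref{key} below proves the hypothesis of \cite{LLLW} for odd $d$; for even $d$ it does so for $p\geq p_d$, whereas \cite{LLLW} assumes it for $p\geq2(d+2)/d$. We do not obtain the gain $1/p$ for $2d/(d-1)\leq p<p_d$, and we do not treat the endpoint $\kappa=1/p$.
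\end{remark}

Both theorems rest on a noncommutative decoupling inequality. For $r\in\{1,2,4,\dots\}$, let $\D_r$ be the partition of $[0,1)^{d-1}$ into dyadic cubes of side $1/r$. Let $v_I$ be the corner of $I\in\D_r$ with the smallest coordinates. Given $A\geq1$, define the following pieces of a paraboloid in $\R^d$ and of a cone in $\R^{d+1}$, where $\xi\in\R^{d-1}$ and $\eta,a\in\R$:
\begin{align*}
 \mathcal P_I&=\Big\{(\xi,\eta):\ |\xi-v_I|_\infty\leq \frac Ar,\ \Big|\eta+\frac{|\xi|^2}2\Big|\leq \frac A{r^2}\Big\},\\
 \mathcal C_I&=\Big\{(\xi,\eta,a):\ \frac1A\leq a\leq A,\ \Big|\frac\xi a-v_I\Big|_\infty\leq \frac Ar,\ \Big|\eta+\frac{|\xi|^2}{2a}\Big|\leq \frac A{r^2}\Big\}.
\end{align*}
Both families are nested: $J\subset I$ implies $\mathcal P_J\subset\mathcal P_I$ and $\mathcal C_J\subset\mathcal C_I$. Put
\[
 \alpha(p)=2(s_p-\kappa_d(p))=\max\{s_p,\ d-1-2d/p\}.
\]

\begin{theorem}\label{dec}
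Let $d\geq2$, $2\leq p<\infty$, $A\geq 1$, $\varepsilon>0$, and let $R$ be dyadic. Then
\begin{equation}\label{decineq}
 \Big\|\sum_{J\in\D_R}f_J\Big\|_p\leq C_{d,p,A,\varepsilon}R^{\alpha(p)+\varepsilon}\Big(\sum_{J\in\D_R}\|f_J\|_p^p\Big)^{1/p}
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(i)] $f_J\in L_p(\N_d)$ has Fourier support in $\mathcal P_J$ for every $J$;
\item[(ii)] $f_J\in L_p(\N_{d+1})$ has Fourier support in $\mathcal C_J$ for every $J$.
\end{itemize}
\end{theorem}

For $\M=\mathbb C$ this is the $\ell_p$ form of the theorem of \cite{BD}. Samuelsen \cite{Sam} transferred scalar decoupling to Schatten classes, with a constant depending on a bounded set that contains the Fourier--Wigner support. The wave equation involves unbounded frequencies, and we need uniformity in $\M$ instead.

The proof in \cite{BD} compares the sizes of the pieces at each point and then applies the multilinear Kakeya inequality to a geometric mean. These steps do not carry over directly, since the pieces of an operator-valued function may be large on subspaces in general position. We keep the iteration over the scales $r,r^2,r^4,\dots$ from \cite{BD,BD2}, but we drive it by a linear inequality. The point is that $p_d/2=(d+1)/(d-1)$ is exactly the exponent in the dual form of the X-ray estimate of Drury \cite{Dr} and Christ \cite{Chr}. We prove a version of that estimate in which the average over lines is taken inside the noncommutative norm (Proposition \ref{xray}). It does not follow formally from the scalar estimate and positivity. Its proof bounds the trace of a cyclic product by two neighbouring pairs of factors, and then uses the spectral projections of the total mass of the test function.

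As in \cite{MSS,HLW}, local smoothing gives maximal inequalities. Stein's spherical means $\mathcal A_t^\sigma$ of order $\sigma\in\mathbb C$ are the multipliers with symbols $m_\sigma(t|\xi|)$, where
\[
 m_\sigma(r)=2^{d/2+\sigma-1}\pi^{d/2}r^{1-d/2-\sigma}J_{d/2+\sigma-1}(r).
\]

\begin{theorem}\label{max}
Let $d\geq2$, $2<p<\infty$ and $\Re\sigma>-\frac{d-2}p-\kappa_d(p)$. Then
\[
 \Big\|{\sup_{t>0}}^+\mathcal A_t^\sigma f\Big\|_{L_p(\N_d)}\leq C_{d,p,\sigma}\|f\|_{L_p(\N_d)},\qquad f\in\mathcal S(\R^d)\otimes\mathcal S(\M).
\]
\end{theorem}

This is the range obtained for scalars by Miao, Yang and Zheng \cite{MYZ}. For $p\geq p_d$ it reads $\Re\sigma>-(d-1)/p$, which is optimal up to the endpoint by \cite{LSSY}.

Our last application concerns the Bochner--Riesz means $B_R^\delta$, with symbols $(1-|\xi|^2/R^2)_+^\delta$. On the quantum torus $\mathbb T^d_\theta$, they were treated for $\delta>s_p$ by Chen, Xu and Yin \cite{CXY}, and in the sharp range for $d=2$ by Lai \cite{Lai}.

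\begin{corollary}\label{BR}
Let $d\geq2$, $2<p<\infty$ and $\delta>s_p-\kappa_d(p)$. Then $B_R^\delta$ is bounded on $L_p$ and $L_{p'}$ of each of $\N_d$, $\Q$ and $\mathbb T^d_\theta$, uniformly in $R>0$, $\M$ and $\theta$. For $p\geq p_d$, this is the conjectured range $\delta>d(\frac12-\frac1p)-\frac12$.
\end{corollary}

The remaining sections are arranged as follows.
\begin{itemize}
\item Section \ref{S2} collects definitions and standard facts.
\item Section \ref{S3} reduces Theorems \ref{opval}, \ref{dec}(ii) and \ref{max} to Theorem \ref{dec}(i).
\item Section \ref{S4} deduces Theorem \ref{dec}(i) from the X-ray estimate, which is proved in Section \ref{S5}.
\item Section \ref{S6} proves \eqref{loc} and Corollary \ref{BR} by transference.
\item Appendix \ref{AP} shows that \eqref{loc} fails for $\kappa>1/p$.
\end{itemize}

\noindent\textbf{Notation:} The symbol $\lesssim$ hides a constant that may depend on $d$, $A$, the exponents and fixed cutoff functions, but never on $\M$, $\theta$ or a scale parameter. Between positive operators it refers to the operator order. We write $m(D)$ for the multiplier with symbol $m$ and kernel $\check m$, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

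\section{Preliminaries}\label{S2}

\subsection{Noncommutative $L_p$ spaces}
Let $\mathcal S(\M)$ be the span of the positive elements of $\M$ whose support has finite trace. For $1\leq p<\infty$, $L_p(\M)$ is its completion under $\|x\|_p=\tau(|x|^p)^{1/p}$, where $|x|^2=x^*x$. We use H\"older's inequality, duality, complex interpolation, and the fact that $0\leq x\leq y$ implies $\|x\|_p\leq\|y\|_p$; see \cite{PX}. We identify $L_p(L_\infty(\Sigma)\ot\M)$ with the Bochner space $L_p(\Sigma;L_p(\M))$. Fourier supports are those of $L_p(\M)$-valued distributions, and $\|f\|_{L_{p,s}}=\|\langle D\rangle^sf\|_p$.

For a scalar function $\varphi$ and an operator-valued function $f$, the Cauchy--Schwarz inequality takes the form (see \cite[Lemma 2.1]{HLW})
\begin{equation}\label{CS}
 \Big|\int\varphi f\Big|^2\leq\int|\varphi|\cdot\int|\varphi|\,|f|^2 .
\end{equation}
By Minkowski's inequality, $\|m(D)f\|_p\leq\|\check m\|_1\|f\|_p$. If $\|\check m_i\|_1\leq C$ and the supports of the $m_i$ have bounded overlap, then interpolation between $p=2$ and $p=\infty$ gives
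\begin{equation}\label{lp}
 \Big(\sum_i\|m_i(D)f\|_p^p\Big)^{1/p}\lesssim C\|f\|_p,\qquad 2\leq p<\infty .
\end{equation}

Let $\mu_t(x)$, $t>0$, be the generalized singular numbers of $x$. They decrease in $t$ and satisfy (see \cite{FK})
\begin{equation}\label{mu}
\begin{gathered}
 \|x\|_p^p=\int_0^\infty\mu_t(x)^p\,dt,\qquad \mu_{2t}(x+y)\leq\mu_t(x)+\mu_t(y),\\
 \tau\big(1_{(\mu_t(x),\infty)}(|x|)\big)\leq t .
\end{gathered}
\end{equation}
The next lemma is a standard consequence of real interpolation; compare the use of atoms in \cite{KT}.

\begin{lemma}\label{sum}
Let $1\leq s_0<s<s_1<\infty$. Suppose that finitely many operators $x_j$, $j\in\Z$, satisfy $\|x_j\|_{s_i}\leq c_j2^{j/s_i}$ for $i=0,1$. Then $\|\sum_jx_j\|_s\lesssim(\sum_jc_j^s2^j)^{1/s}$.
\end{lemma}

\begin{proof}
Let $x=\sum_jx_j$, and split the sum at $j=k$. By \eqref{mu} and the bound $\mu_t(y)\leq t^{-1/s_i}\|y\|_{s_i}$,
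\[
 2^{k/s}\mu_{2^{k+1}}(x)\leq\sum_{j\leq k}c_j2^{j/s}2^{-(k-j)(\frac1{s_0}-\frac1s)}+\sum_{j>k}c_j2^{j/s}2^{-(j-k)(\frac1s-\frac1{s_1})}.
\]
Take the $\ell_s$ norm in $k$ and apply Young's inequality.
\end{proof}

\subsection{Noncommutative maximal norms}
The notation $\|\sup^+_tx_t\|_p$ stands for the norm of $(x_t)$ in $L_p(\M;\ell_\infty)$; see \cite{Jun} and \cite[Section 2.2]{HLW}. We need only two properties. It satisfies the triangle inequality, and for self-adjoint $x_t$ it is at most $\|a\|_p$ whenever $-a\leq x_t\leq a$ for all $t$. Mei's maximal inequality \cite[Theorem 3.3]{Mei} states that for $1<p<\infty$ and positive $f\in L_p(\N_d)$ there is an $a$ with $\|a\|_p\lesssim\|f\|_p$ that dominates the averages of $f$ over centred balls of all radii.

\subsection{Quantum Euclidean spaces}
We follow the conventions of \cite[Section 2.3]{HLW}; see also \cite{GJP}. The algebra $\Q$ is generated by unitaries $U_\theta(\xi)$, $\xi\in\R^d$, with
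\[
 U_\theta(\xi)U_\theta(\zeta)=e^{\frac i2(\zeta,\theta\xi)}U_\theta(\xi+\zeta).
\]
Its Schwartz class consists of the operators $U_\theta(g)=\int g(\xi)U_\theta(\xi)\,d\xi$ with $g\in\mathcal S(\R^d)$, and its trace is given by $\tau_\theta(U_\theta(g))=g(0)$. Multipliers act by $m(D)U_\theta(g)=U_\theta(mg)$, and $\Delta_\theta$ has symbol $-|\xi|^2$.

The formula $\beta_yU_\theta(\xi)=e^{iy\cdot\xi}U_\theta(\xi)$ defines a trace-preserving action of $\R^d$, which is strongly continuous on $L_p$ for $p<\infty$. For Schwartz symbols,
\begin{equation}\label{orbit}
 m(D)x=\int_{\R^d}\check m(y)\,\beta_{-y}x\,dy .
\end{equation}
The same holds on $\mathbb T^d_\theta$, where the frequencies range over $\Z^d$; see \cite{CXY}.

\section{Proof of the main Theorems}\label{S3}

The following single-frequency estimate is proved in Subsection \ref{S33}.

\begin{proposition}\label{key}
Let $\psi\in C_c^\infty(\R^d\setminus\{0\})$, $2\leq p<\infty$ and $\varepsilon>0$. For $\lambda\geq1$, $k\in\Z$ and $f\in L_p(\N_d)$,
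\[
 \Big(\int_k^{k+1}\big\|e^{it|D|}\psi(D/\lambda)f\big\|_p^p\,dt\Big)^{1/p}\lesssim(1+|k|)^{d+1}\lambda^{s_p-\kappa_d(p)+\varepsilon}\|f\|_p .
\]
\end{proposition}

Fix $\phi\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\Z}\phi(2^{-j}r)=1$ for $r>0$. Set $\phi_j(\xi)=\phi(2^{-j}|\xi|)$ for $j\geq1$ and $\phi_0=1-\sum_{j\geq1}\phi_j$. Fix also $\psi_*\in C_c^\infty(\R^d\setminus\{0\})$ equal to $1$ for $\frac14\leq|\xi|\leq2$.

\subsection{Proof of Theorem \ref{opval}}
Let $s=s_p-\kappa$ and
\[
 m^0_{t,j}(\xi)=\cos(t|\xi|)\langle\xi\rangle^{-s}\phi_j(\xi),\qquad
 m^1_{t,j}(\xi)=\frac{\sin(t|\xi|)}{|\xi|}\langle\xi\rangle^{1-s}\phi_j(\xi).
\]
For $j=0$ these symbols stay in a bounded subset of $C_c^\infty$ when $t\in[1,2]$. For $j\geq1$, each is a sum of two terms $e^{\pm it|\xi|}\psi_*(2^{-j}\xi)b(\xi)$, with $b$ independent of $t$ and $\|\check b\|_1\lesssim2^{-js}$. Since $s>s_p-\kappa_d(p)$, Proposition \ref{key} with $k=1$ and $k=-2$ gives some $\varepsilon>0$ for which
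\begin{equation}\label{pieces}
 \Big(\int_1^2\|m^i_{t,j}(D)F\|_p^p\,dt\Big)^{1/p}\lesssim2^{-\varepsilon j}\|F\|_p,\qquad i=0,1,\quad j\geq0 .
\end{equation}
Apply this to $F=\langle D\rangle^sf$ and $F=\langle D\rangle^{s-1}g$, and sum over $j$. \qed

\subsection{Proof of Theorem \ref{max}}
We follow the scheme of \cite{MSS} and \cite[Section 3]{HLW}. Let $\mathcal A_{t,j}$ have symbol $m_\sigma(t|\xi|)\phi_j(t\xi)$. The kernel of $\mathcal A_{t,0}$ is the $L_1$-normalized dilate of a Schwartz function. Writing $f$ as a combination of four positive elements, we can therefore bound $(\mathcal A_{t,0}f)_{t>0}$ by Mei's inequality.

Let $j\geq1$, and let $F(t)$ be the real or the imaginary part of $\mathcal A_{t,j}f$. Divide each interval $[2^k,2^{k+1}]$, $k\in\Z$, into $2^j$ equal intervals $E$. For $t\in E$, the fundamental theorem of calculus gives
\[
 \pm F(t)\leq G_E:=\frac1{|E|}\int_E|F(s)|\,ds+\int_E|F'(s)|\,ds .
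\]
Since $x\mapsto x^{1/p}$ is operator monotone, $(\sum_EG_E^p)^{1/p}$ dominates every $G_E$. By H\"older's inequality, it follows that
\begin{equation}\label{sob}
\begin{split}
 \Big\|{\sup_{t>0}}^+F(t)\Big\|_p^p&\leq\sum_E\|G_E\|_p^p\\
 &\lesssim2^j\int_0^\infty\big(\|F(t)\|_p^p+\|2^{-j}tF'(t)\|_p^p\big)\frac{dt}t .
\end{split}
\end{equation}

For $r\geq1$ one has $m_\sigma(r)=r^{-(d-1)/2-\sigma}\sum_\pm e^{\pm ir}a_\pm(r)$, where $a_\pm$ are symbols of order zero. Hence, for $t\in[1,2]$, both $\mathcal A_{t,j}$ and $2^{-j}t\partial_t\mathcal A_{t,j}$ have the form
\[
 2^{-j(\frac{d-1}2+\sigma)}\sum_\pm b_{\pm,t,j}(2^{-j}D)\,e^{\pm it|D|}\psi_*(2^{-j}D)^2,
\]
with $b_{\pm,t,j}$ in a bounded subset of $C_c^\infty$. By Proposition \ref{key} and dilation, the integral over $[2^k,2^{k+1}]$ in \eqref{sob} is at most a constant times
\[
 2^{jp(-\frac{d-1}p-\kappa_d(p)-\Re\sigma+\varepsilon)}\|\psi_*(2^{k-j}D)f\|_p^p .
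\]
Summing over $k$ by \eqref{lp}, we obtain
\[
 \Big\|{\sup_{t>0}}^+\mathcal A_{t,j}f\Big\|_p\lesssim2^{j(-\frac{d-2}p-\kappa_d(p)-\Re\sigma+\varepsilon)}\|f\|_p .
\]
For small $\varepsilon$ this is summable in $j$. \qed

\subsection{Proof of Proposition \ref{key}}\label{S33}
We assume Theorem \ref{dec}(ii) and argue as in \cite{Wo}. For bounded $\lambda$ the kernel has $L_1$ norm $O((1+|t|)^{d+1})$, so we may take $\lambda$ large. Choose a dyadic $R$ with $R^2\leq\lambda<4R^2$.

Write $\xi=(\xi',\xi_d)$ and $v(\xi)=\xi'/(|\xi|+\xi_d)$. After a finite partition of unity and rotations, we may assume that $v(\xi)\in[\frac14,\frac34]^{d-1}$ on the support of $\psi$. Take $\zeta\in C_c^\infty((-1,1)^{d-1})$ whose integer translates sum to $1$, and put
\[
 \psi_J(\xi)=\psi(\xi/\lambda)\,\zeta\big(R(v(\xi)-v_J)\big),\qquad J\in\D_R .
\]
Then $\sum_J\psi_J=\psi(\cdot/\lambda)$.

The support of $\psi_J$ lies in a box of length $O(\lambda)$ in some unit direction $e_J$ and of width $O(\lambda^{1/2})$ in the orthogonal directions. After this box is rescaled to unit size, the derivatives of $e^{it(|\xi|-e_J\cdot\xi)}\psi_J(\xi)$ up to order $d+1$ are $O((1+|t|)^{d+1})$; see \cite[Chapter IX, \S4]{St}. The kernel of $e^{it|D|}\psi_J(D)$ therefore has $L_1$ norm $O((1+|t|)^{d+1})$.

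Let $\chi$ be a Schwartz function with $|\chi|\geq1$ on $[0,1]$ and $\widehat\chi$ supported in $[-1,1]$. Set $u_J(\cdot,t)=\chi(t-k)e^{it|D|}\psi_J(D)f$. By \eqref{lp},
\begin{equation}\label{uJ}
 \Big(\sum_J\|u_J\|_{L_p(\N_{d+1})}^p\Big)^{1/p}\lesssim(1+|k|)^{d+1}\|f\|_p .
\end{equation}
The Fourier support of $u_J$ consists of points $(\xi,\omega)$ with $\xi\in\operatorname{supp}\psi_J$ and $|\omega-|\xi||\leq1$. Consider the linear coordinates
\[
 \tilde\xi=\frac{\xi'}\lambda,\qquad\eta=\frac{\xi_d-\omega}{2\lambda},\qquad a=\frac{\xi_d+\omega}\lambda .
\]
If $\omega=|\xi|$, then $a\approx1$, $\tilde\xi/a=v(\xi)$ and $\eta+|\tilde\xi|^2/(2a)=0$. Changing $\omega$ by at most $1$ changes these quantities by $O(R^{-2})$. So in these coordinates $u_J$ has Fourier support in $\mathcal C_J$, with $A$ depending only on $d$ and $\psi$. The inequality \eqref{decineq} is invariant under linear changes of variables. Combining it with \eqref{uJ} and $R^{\alpha(p)}\leq\lambda^{s_p-\kappa_d(p)}$ finishes the proof. \qed

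\subsection{Proof of Theorem \ref{dec}(ii)}
We assume part (i) and use the iteration of Pramanik and Seeger \cite{PS}, as in \cite{BD}. Fix an integer $\ell\geq1$ and a dyadic $K$ with $R^{1/\ell}\leq K<2R^{1/\ell}$. Apply a smooth partition of unity in the variable $a$ at scale $K^{-2}$. At the cost of a factor $O(K^2)$, we may then assume that $|a-a_0|\leq K^{-2}$ on all the Fourier supports, for some $a_0\in[1/A,A]$.

Put $r_i=\min\{K^i,R\}$ and $f_I=\sum_{J\subset I}f_J$. Fix $0\leq i<\ell$, and let $r=r_i$, $\rho=r_{i+1}/r_i\leq K$ and $I\in\D_r$. Keep $a$ and make the linear substitution
\[
 \tilde\xi=\frac r{a_0}(\xi-av_I),\qquad\tilde\eta=\frac{r^2}{a_0}\Big(\eta+v_I\cdot\xi-\frac a2|v_I|^2\Big).
\]
It satisfies
\[
 \tilde\xi=\frac a{a_0}\,r\Big(\frac\xi a-v_I\Big),\qquad
 \tilde\eta+\frac{a_0}{a}\frac{|\tilde\xi|^2}{2}=\frac{r^2}{a_0}\Big(\eta+\frac{|\xi|^2}{2a}\Big).
\]
Let $I'\in\D_{r\rho}$ with $I'\subset I$. Since $a/a_0=1+O(\rho^{-2})$, on the Fourier support of $f_{I'}$ we have
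\[
 \tilde\xi=r(v_{I'}-v_I)+O(\rho^{-1}),\qquad\tilde\eta+|\tilde\xi|^2/2=O(\rho^{-2}).
\]
Thus $(\tilde\xi,\tilde\eta)\in\mathcal P_{r(I'-v_I)}$, with a larger constant depending only on $d$ and $A$. Apply part (i) with the coefficient algebra $L_\infty(\R)\ot\M$, which absorbs the variable dual to $a$. This gives
\[
 \|f_I\|_p\lesssim\rho^{\alpha(p)+\varepsilon}\Big(\sum_{I'\subset I}\|f_{I'}\|_p^p\Big)^{1/p}.
\]
The $\ell$ steps together yield \eqref{decineq} with the constant $C_{\ell,\varepsilon}R^{\alpha(p)+\varepsilon+2/\ell}$. As $\ell$ and $\varepsilon$ are arbitrary, the proof is complete. \qed

\section{Proof of Theorem \ref{dec}(i)}\label{S4}

For a function $h(y,v)$ on $\R^{d-1}\times\R^{d-1}$, define
\[
 X^*h(x,t)=\int_{\R^{d-1}}h(x-tv,v)\,dv,\qquad(x,t)\in[0,1]^{d-1}\times[0,1].
\]
The next proposition, proved in Section \ref{S5}, is the only geometric input.

\begin{proposition}\label{xray}
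Let $\frac{d+1}d<q<\frac{d+1}{d-1}$ and $0<\gamma<\frac{d+1}{q'}-1$. Let $h\in L_q(\N_{2d-2})$ be positive and vanish outside a bounded set. Then for every $K\geq1$,
\[
 \|X^*h\|_{L_q(L_\infty([0,1]^d)\ot\M)}\lesssim K\Big\|\iint h(y,v)\,dy\,dv\Big\|_{L_q(\M)}+K^{-\gamma}\|h\|_{L_q(\N_{2d-2})}.
\]
\end{proposition}

Note that $\gamma<1$, and that $\gamma$ may be taken arbitrarily close to $1$ when $q$ is close to $p_d/2$.

\subsection{Some lemmas}
Fix $q,\gamma$ as above and put $p=2q$. Let $(f_J)_{J\in\D_R}$ be as in Theorem \ref{dec}(i). For dyadic $r\leq R$ and $I\in\D_r$, the function $f_I=\sum_{J\subset I}f_J$ has Fourier support in $\mathcal P_I$. Set
\[
 S(r)=\Big\|\sum_{I\in\D_r}|f_I|^2\Big\|_q,\qquad T(r)=r^{(d-1)/q'}\Big(\sum_{I\in\D_r}\|f_I\|_p^p\Big)^{1/q}.
\]
H\"older's inequality and \eqref{CS} give
\begin{equation}\label{trivial}
 S(r)\leq T(r),\qquad\Big\|\sum_Jf_J\Big\|_p^2\leq r^{d-1}S(r).
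\end{equation}

For $I\in\D_r$, the affine map
\[
 L_I(\xi,\eta)=\big(r(\xi-v_I),\ r^2(\eta+v_I\cdot\xi-|v_I|^2/2)\big)
\]
multiplies the quantity $\eta+|\xi|^2/2$ by $r^2$. It therefore maps $\mathcal P_J$ onto $\mathcal P_{r(J-v_I)}$ for every dyadic $J\subset I$. Choose $\Phi\in C_c^\infty(\R^d)$ equal to $1$ near $\mathcal P_{[0,1)^{d-1}}$ and supported in the corresponding set with $2A$ in place of $A$. Let $\varphi_I$ be the kernel of $\Phi\circ L_I$. Then $f_I=\varphi_I*f_I$, and
\[
 |\varphi_I(x,t)|\lesssim w_I(x,t):=r^{-d-1}\Big(1+\frac{|x-tv_I|}r+\frac{|t|}{r^2}\Big)^{-2d-1}.
\]
Since $\|w_I\|_1\approx1$, the inequality \eqref{CS} gives
\begin{equation}\label{const}
 |f_I|^2\lesssim g_I:=w_I*|f_I|^2,\qquad\|g_I\|_q\lesssim\|f_I\|_p^2 .
\end{equation}
We also use the isotropic weights $w_\rho(z)=\rho^{-d}(1+|z|/\rho)^{-d-1}$ on $\R^d$.

\begin{lemma}\label{orth}
If $r^2\leq R$, then $\big\|w_{r^2}*\sum_{I\in\D_r}|f_I|^2\big\|_q\lesssim S(r^2)$.
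\end{lemma}

\begin{proof}
Let $\rho=r^2$. Take a Schwartz function $\chi$ on $\R^d$ with compact Fourier support and $|\chi|\geq1$ on the unit ball, and put $\Psi(z)=\rho^{-d}|\chi(z/\rho)|^2$. Fix $z$, and for $I'\in\D_\rho$ let $F_{I'}=\chi((z-\cdot)/\rho)f_{I'}$. On the Fourier support of $F_{I'}$ we have $\xi=v_{I'}+O(1/\rho)$. By Parseval's identity, $\int F_{I'}^*F_{I''}=0$ for all but $O(1)$ cubes $I''$. Using $x^*y+y^*x\leq|x|^2+|y|^2$ on the remaining terms, we get
\[
 \Psi*|f_I|^2\lesssim\sum_{I'\in\D_\rho,\ I'\subset I}\Psi*|f_{I'}|^2,\qquad I\in\D_r .
\]
Now sum over $I$, and use $w_\rho\lesssim w_\rho*\Psi$ and $\|w_\rho*\Psi\|_1\lesssim1$.
\end{proof}

The following lemma takes the place of the ball inflation inequality of \cite{BD2}.

\begin{lemma}\label{inflate}
If $r^2\leq R$ and $K\geq1$, then $S(r)\lesssim K\,S(r^2)+K^{-\gamma}\,T(r)$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{xray} with $\N_d$ as the coefficient algebra. For $y\in[-1,1]^{d-1}$ and $v\in I\in\D_r$, put
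\[
 h(y,v)=g_I\big(\cdot+r^2(y,0)\big)\in L_q(\N_d),
\]
and let $h=0$ otherwise. By \eqref{const},
\begin{equation}\label{h1}
 \|h\|_q\lesssim\Big(r^{-(d-1)}\sum_I\|f_I\|_p^p\Big)^{1/q}=r^{-(d-1)}T(r).
\end{equation}

Let $(x,t)\in[0,1]^d$ and $v\in I$, so that $x-tv\in[-1,1]^{d-1}$. The points $r^2(x,t)$ and $r^2(x-tv,0)$ differ by $r^2t(v,1)$. Since $|v-v_I|\lesssim1/r$, translation by this vector changes $w_I$ by at most a bounded factor. Hence
\[
 \big|f_I\big(\cdot+r^2(x,t)\big)\big|^2\lesssim g_I\big(\cdot+r^2(x,t)\big)\lesssim h(x-tv,v).
\]
Integrate in $v$, and use the translation invariance of the norm of $L_q(\N_d)$. This gives
\begin{equation}\label{h2}
 r^{-(d-1)}S(r)\lesssim\|X^*h\|_q .
\end{equation}

Finally, for $z=(x,t)\in\R^d$ and $y\in[-1,1]^{d-1}$,
\[
 w_I\big(z+r^2(y,0)\big)\lesssim r^{-d-1}\Big(1+\frac{|x+r^2y-tv_I|}r\Big)^{-d}\Big(1+\frac{|z|}{r^2}\Big)^{-d-1}.
\]
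The integral of the right side in $y$ is $O(w_{r^2}(z))$. Thus
\[
 \iint h\,dy\,dv\lesssim r^{-(d-1)}\,w_{r^2}*\sum_I|f_I|^2 ,
\]
and Lemma \ref{orth} gives $\|\iint h\|_q\lesssim r^{-(d-1)}S(r^2)$. Insert this bound, \eqref{h1} and \eqref{h2} into Proposition \ref{xray}.
\end{proof}

\subsection{The iteration}
Let $\mathrm{Dec}(R)$ be the least constant such that
\[
 \Big\|\sum_Jf_J\Big\|_p^2\leq\mathrm{Dec}(R)\,T(R)
\]
for all $\M$ and all families as above. By \eqref{trivial}, $\mathrm{Dec}(R)\leq R^{d-1}$. Let $\nu_0$ be the infimum of those $\nu\geq0$ for which $\mathrm{Dec}(R)\lesssim R^\nu$. We claim that
\begin{equation}\label{nu}
 \nu_0\leq(d-1)(1-\gamma).
\end{equation}

Fix $\nu>\nu_0$. Rescaling each $f_I$ by $L_I$ gives
\begin{equation}\label{resc}
 T(r)\leq\mathrm{Dec}(R/r)\,T(R)\lesssim R^\nu r^{-\nu}\,T(R).
\end{equation}
Define $a_0=1$ and $a_{j+1}=(1+2\gamma a_j)/(1+\gamma)$. Since $\gamma<1$, this sequence increases to $1/(1-\gamma)$. We show by induction on $j$ that
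\begin{equation}\label{ind}
 S(r)\lesssim_jR^\nu r^{-a_j\nu}\,T(R)\qquad\text{whenever }r^{2^j}\leq R .
\end{equation}
The case $j=0$ follows from \eqref{trivial} and \eqref{resc}. Assume \eqref{ind} for $j$, and let $r^{2^{j+1}}\leq R$. Lemma \ref{inflate} and \eqref{resc} give
\[
 S(r)\lesssim_j\big(Kr^{-2a_j\nu}+K^{-\gamma}r^{-\nu}\big)R^\nu\,T(R).
\]
With $K=r^{(2a_j-1)\nu/(1+\gamma)}\geq1$, both terms in parentheses equal $r^{-a_{j+1}\nu}$. This proves \eqref{ind}.

Suppose that \eqref{nu} fails. Choose $j$ with $a_j\nu_0>d-1$, and put $c=2^{-j}(a_j\nu_0-d+1)>0$. Let $r$ be the largest dyadic number with $r^{2^j}\leq R$. By \eqref{trivial} and \eqref{ind},
\[
 \mathrm{Dec}(R)\lesssim R^\nu r^{d-1-a_j\nu}\lesssim R^{\nu-c}
\]
for every $\nu>\nu_0$. This contradicts the definition of $\nu_0$, so \eqref{nu} holds.

Now $(d-1)/(2q')=s_p$, and $\gamma$ can be taken close to $1$ when $p$ is close to $p_d$. We have therefore shown that, given $\varepsilon>0$, the inequality \eqref{decineq} holds for all $p<p_d$ sufficiently close to $p_d$, and for every $A$.

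To reach the other exponents, consider the linear map
\[
 (F_J)_{J\in\D_R}\mapsto\sum_J\varphi_J*F_J
\]
from $\ell_p(L_p(\N_d))$ to $L_p(\N_d)$. Its norm is $O(1)$ for $p=2$ by Plancherel's theorem, and $O(R^{d-1})$ for $p=\infty$. For some $p_*<p_d$, as close to $p_d$ as we wish, it is $O(R^{\alpha(p_*)+\varepsilon})$, by the case just proved with $2A$ in place of $A$. The function $\alpha$ is continuous, has $\alpha(2)=0$ and $\alpha(\infty)=d-1$, and is affine in $1/p$ on each side of $p_d$. Interpolating on both sides of $p_*$, with $p_*$ close enough to $p_d$, gives the bound $O(R^{\alpha(p)+2\varepsilon})$ for every $p\geq2$. Since $\varphi_J*f_J=f_J$, the proof is complete. \qed

\section{Proof of Proposition \ref{xray}}\label{S5}

Let $\mathcal B=L_\infty([0,1]^d)\ot\M$, and extend its elements by zero to $\R^d$. The adjoint of $X^*$ is the X-ray transform
\[
 XW(y,v)=\int_0^1W(y+tv,t)\,dt,\qquad(y,v)\in\R^{2d-2}.
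\]
Throughout this section, $m=(d+1)/2$.

\subsection{A trace inequality}
The change of variables in the next proof is Drury's \cite{Dr}. The additional point is that two pairs of neighbouring factors in a cyclic product carry the whole estimate.

\begin{lemma}\label{drury}
If $W\in L_1(\mathcal B)$ and $0\leq W\leq1$, then
\[
 \iint\tau\big((XW(y,v))^{d+1}\big)\,dy\,dv\lesssim\tau\Big(\Big(\int_{[0,1]^d}W\Big)^2\Big).
\]
\end{lemma}

\begin{proof}
Let $n=d+1$, and let $F\in L_1([0,1];L_1(\M))$ satisfy $0\leq F\leq1$. We first show that
\begin{equation}\label{line}
 \tau\Big(\Big(\int_0^1F\Big)^n\Big)\leq n(2n)^{n-2}\int_0^1\!\!\int_0^1|s-t|^{d-1}\tau\big(F(s)F(t)\big)\,ds\,dt .
\end{equation}
The left side is the integral of $\tau(F(t_1)\cdots F(t_n))$ over $[0,1]^n$. With indices taken modulo $n$, put $Z_i=F(t_i)^{1/2}F(t_{i+1})^{1/2}$. Then
\[
 \tau\big(F(t_1)\cdots F(t_n)\big)=\tau(Z_1\cdots Z_n),
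\]
where $\|Z_i\|_\infty\leq1$ and $\|Z_i\|_2^2=\tau(F(t_i)F(t_{i+1}))$.

Let $\Delta=\max_it_i-\min_it_i$, which is positive almost everywhere. The positions of the minimum and the maximum cut the cycle $t_1,\dots,t_n,t_1$ into two arcs. Each arc contains a step of length at least $\Delta/n$. If these steps have indices $k\neq l$, then H\"older's inequality gives
\[
 |\tau(Z_1\cdots Z_n)|\leq\|Z_k\|_2\|Z_l\|_2\leq\sum_{i=1}^n1_{\{\Delta\leq n|t_i-t_{i+1}|\}}\,\tau\big(F(t_i)F(t_{i+1})\big).
\]
In the $i$th term, each of the other $n-2=d-1$ variables is confined to an interval of length $2n|t_i-t_{i+1}|$. Integrating them out proves \eqref{line}.

Apply \eqref{line} to $F(t)=W(y+tv,t)$ and integrate in $(y,v)$. For $s\neq t$, the map $(y,v)\mapsto(y+sv,y+tv)$ has Jacobian $|s-t|^{d-1}$, which absorbs the weight. What remains is
\[
 \int_{[0,1]^d}\int_{[0,1]^d}\tau\big(W(z)W(z')\big)\,dz\,dz'=\tau\Big(\Big(\int W\Big)^2\Big).\qedhere
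\]
\end{proof}

\subsection{The X-ray transform of a projection}
We next bound the transform of a projection by an operator that does not depend on the line, plus a small remainder.

\begin{lemma}\label{proj}
Let $P\in\mathcal B$ be a projection of finite trace $|P|$, and let $K\geq1$. There are positive operators $G\in\M$ and $H\in L_{2m}(\N_{2d-2})$ such that $XP(y,v)\leq G+H(y,v)$ almost everywhere and, for every $s\in(m,2m]$,
\[
 \|G\|_s\lesssim_sK|P|^{1/s},\qquad\|H\|_s\lesssim_sK^{1-2m/s}|P|^{1/s}.
\]
\end{lemma}

\begin{proof}
Let $a=\int_{[0,1]^d}P$, so that $0\leq a\leq1$ and $\tau(a)=|P|$. For $k\geq0$, put
\[
 e_k=1_{(2^{-k-1},2^{-k}]}(a),\qquad P_k=e_kPe_k,\qquad\lambda_k=K2^{-k/m}.
\]
Then $\tau(e_k)\leq2^{k+1}|P|$, $0\leq P_k\leq e_k$ and $\int P_k=ae_k\leq2^{-k}e_k$. Lemma \ref{drury} gives
\[
 \|XP_k\|_{2m}^{2m}\lesssim2^{-2k}\tau(e_k).
\]
Let $H_k=XP_k\,1_{(\lambda_k,\infty)}(XP_k)$. Since $XP_k=e_k(XP_k)e_k$, we have $XP_k\leq\lambda_ke_k+H_k$. For $m<s\leq2m$,
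\begin{align*}
 \|\lambda_ke_k\|_s^s&=K^s2^{-ks/m}\tau(e_k),\\
 \|H_k\|_s^s&\leq\lambda_k^{s-2m}\|XP_k\|_{2m}^{2m}\lesssim K^{s-2m}2^{-ks/m}\tau(e_k).
\end{align*}
Moreover, $2^{-ks/m}\tau(e_k)\leq2^{1-k(s/m-1)}|P|$ decays geometrically in $k$. Hence the operators
\[
 G=2\sum_{k\geq0}(k+1)^2\lambda_ke_k,\qquad H=2\sum_{k\geq0}(k+1)^2H_k
\]
satisfy the required norm estimates.

It remains to compare $XP$ with $G+H$. Let $E_N=e_0+\dots+e_N$. By \eqref{CS} and $\sum_k(k+1)^{-2}\leq2$,
\[
 E_NPE_N=\Big|\sum_{k\leq N}Pe_k\Big|^2\leq2\sum_{k\leq N}(k+1)^2P_k .
\]
Consequently $E_N(XP)E_N\leq G+H$. The projections $E_N$ increase to the support $e$ of $a$. Since $\int(1-e)P(1-e)=0$, we have $P=ePe$. Letting $N\to\infty$ gives $XP\leq G+H$.
\end{proof}

\subsection{Conclusion of the proof}
Let $s=q'\in(m,2m)$. Choose $m<s_0<s<s_1<2m$ with $\gamma\leq2m/s_1-1$. By duality and density, it suffices to test $X^*h$ against positive $W\in\mathcal S(\mathcal B)$ with finite spectrum and $\|W\|_s\leq1$.

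For $j\in\Z$, let $c_j=\mu_{2^j}(W)$ and $P_j=1_{(c_{j+1},c_j]}(W)$. Only finitely many $P_j$ are nonzero. By \eqref{mu},
\[
 W\leq\sum_jc_jP_j,\qquad|P_j|\leq2^{j+1},\qquad\sum_jc_j^s2^j\leq2 .
\]
Let $G_j,H_j$ be given by Lemma \ref{proj} for $P_j$. For $i=0,1$ they satisfy
\[
 \|G_j\|_{s_i}\lesssim K2^{j/s_i},\qquad\|H_j\|_{s_i}\lesssim K^{-\gamma}2^{j/s_i}.
\]
By Lemma \ref{sum}, the sums $G=\sum_jc_jG_j$ and $H=\sum_jc_jH_j$ satisfy $\|G\|_s\lesssim K$ and $\|H\|_s\lesssim K^{-\gamma}$. Also $XW\leq G+H$. Since $h$ is positive and $G$ does not depend on $(y,v)$,
\begin{align*}
 \int_{[0,1]^d}\tau(W\,X^*h)&=\iint\tau(XW\,h)\leq\tau\Big(G\iint h\Big)+\iint\tau(Hh)\\
 &\lesssim K\Big\|\iint h\Big\|_q+K^{-\gamma}\|h\|_q .
\end{align*}
This proves Proposition \ref{xray}. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{BR}}\label{S6}

We use Calder\'on's transference argument \cite{Cal}. Variants for quantum spaces appear in \cite{CXY,HLW,LL}.

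\begin{lemma}\label{trans}
Let $\M$ be $\Q$ or $\mathbb T^d_\theta$, and let $1\leq p<\infty$. Let $t\mapsto m_t$ be continuous from $[1,2]$ to $\mathcal S(\R^d)$. If
\[
 \Big(\int_1^2\|m_t(D)F\|_p^p\,dt\Big)^{1/p}\leq C\|F\|_p
\]
for all $F\in L_p(\N_d)$, then the same inequality holds with $F$ replaced by any $x\in L_p(\M)$.
\end{lemma}

\begin{proof}
Let $B_L$ be the ball of radius $L$ about the origin, and put $F(y)=1_{B_{L+\sqrt L}}(y)\beta_yx$. For $y\in B_L$, \eqref{orbit} gives
\[
 \big\|m_t(D)F(y)-\beta_y(m_t(D)x)\big\|_p\leq\|x\|_p\int_{|z|>\sqrt L}|\check m_t(z)|\,dz .
\]
The right side tends to zero as $L\to\infty$, uniformly in $t$ and $y$. Each $\beta_y$ is an isometry of $L_p(\M)$, so
\[
 \Big(\int_1^2\|m_t(D)x\|_p^p\,dt\Big)^{1/p}\leq C\Big(\frac{|B_{L+\sqrt L}|}{|B_L|}\Big)^{1/p}\|x\|_p+o(1).
\]
Let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{trans}, the estimate \eqref{pieces} holds on $L_p(\Q)$ with the same constant. With $s=s_p-\kappa$, the solution of \eqref{wave} is
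\[
 u(t)=\sum_{j\geq0}\big(m^0_{t,j}(D)\langle D\rangle^sx_0+m^1_{t,j}(D)\langle D\rangle^{s-1}x_1\big),
\]
and the series converges in $\mathcal S(\Q)$. Summing \eqref{pieces} over $j$ gives \eqref{loc}. The last assertion of the theorem is proved in Appendix \ref{AP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BR}]
We use the implication from local smoothing observed in \cite{Sog}. Put $\varphi(r)=r^\delta\phi(r)$, and choose $\psi\in C_c^\infty(\R^d\setminus\{0\})$ equal to $(1+|\xi|)^\delta$ for $\frac12\leq|\xi|\leq1$. Then
\[
 (1-|\xi|^2)_+^\delta=b_0(\xi)+\sum_{j\geq3}2^{-j\delta}b_j(\xi),\qquad b_j(\xi)=\varphi\big(2^j(1-|\xi|)\big)\psi(\xi),
\]
with $b_0\in C_c^\infty(\R^d)$. For $\lambda=2^j$,
\[
 b_j(\xi/\lambda)=\frac1{2\pi}\int_\R\widehat\varphi(t)e^{it\lambda}e^{-it|\xi|}\psi(\xi/\lambda)\,dt .
\]
Split the integral into unit intervals, and use Proposition \ref{key} and the rapid decay of $\widehat\varphi$. By dilation invariance, $b_j(D/R)$ has norm $O(2^{j(s_p-\kappa_d(p)+\varepsilon)})$ on $L_p(\N_d)$ for every $R>0$. Lemma \ref{trans}, applied to a constant family, gives the same bound on $\Q$ and $\mathbb T^d_\theta$. Summation over $j$ gives the result on $L_p$, and duality gives it on $L_{p'}$.
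\end{proof}

\appendix
\section{Sharpness for every deformation}\label{AP}

Let $2<p<\infty$, and suppose that \eqref{loc} holds for some $\theta$. We show that $\kappa\leq1/p$. The idea, in the spirit of de Leeuw \cite{dL}, is to restrict the estimate to a lattice of commuting unitaries.

Using a basis in which the form $(\cdot,\theta\,\cdot)$ has entries $0,\pm1$, choose a lattice $\Lambda\subset\R^d$ of full rank with $(k,\theta l)\in4\pi\Z$ for all $k,l\in\Lambda$. Let $\mathbb T$ be the dual torus, with its probability measure. Let $f(y)=\sum_{k\in\Lambda}c_ke^{ik\cdot y}$ be a trigonometric polynomial with $c_0=0$. Fix a nonzero $\varphi\in C_c^\infty(\R^d)$, and put
\[
 \Phi(z)=\int\varphi(\xi)e^{iz\cdot\xi}\,d\xi,\qquad g_M(\xi)=\sum_kc_kM^d\varphi\big(M(\xi-k)\big).
\]
We claim that for every symbol $b$ that is smooth away from the origin,
\begin{equation}\label{limit}
 \lim_{M\to\infty}M^{-d}\|U_\theta(bg_M)\|_p^p=(2\pi)^{-d}\|\Phi\|_{L_p(\R^d)}^p\|b(D)f\|_{L_p(\mathbb T)}^p .
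\end{equation}

First replace $p$ by an even integer $2n\geq2$. By the Weyl relation, $\tau_\theta(|U_\theta(bg_M)|^{2n})$ is an integral over $\xi_1-\xi_2+\dots-\xi_{2n}=0$. Its integrand is a product of $n$ factors $bg_M$, $n$ conjugate factors, and a continuous phase that equals $1$ on $\Lambda^{2n}$. Substitute $\xi_i=k_i+\eta_i/M$. For large $M$ the constraint separates into the same constraint on the $k_i$ and on the $\eta_i$. Letting $M\to\infty$ gives \eqref{limit} for this exponent.

The norms $\|U_\theta(bg_M)\|_\infty\leq\|bg_M\|_1$ are bounded in $M$. We may therefore approximate $r^{p/2-1}$ uniformly by polynomials on an interval that contains all the relevant spectra, and multiply by $r$. The case $n=1$ controls the error, and \eqref{limit} follows.

Apply \eqref{loc} to $x_0=U_\theta(g_M)$ and $x_1=i|D|x_0$, and let $s=s_p-\kappa$. By \eqref{limit} and Fatou's lemma,
\begin{equation}\label{torus}
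 \|e^{it|D|}f\|_{L_p([1,2]\times\mathbb T)}\lesssim\|\langle D\rangle^sf\|_{L_p(\mathbb T)}+\||D|\langle D\rangle^{s-1}f\|_{L_p(\mathbb T)}.
\end{equation}
We test this on the classical focusing example $c_k=\psi(k/\lambda)e^{-3i|k|/2}$, where $\psi\in C_c^\infty(\R^d\setminus\{0\})$ is radial, nonnegative and nonzero, and $\lambda$ is large.

For a small constant $c>0$, we have $|e^{it|D|}f(y)|\gtrsim\lambda^d$ when $|y|+|t-\frac32|\leq c/\lambda$. So the left side of \eqref{torus} is $\gtrsim\lambda^{d-(d+1)/p}$. By Poisson summation, the two functions on the right are periodizations of Euclidean kernels. By stationary phase, these kernels are bounded for every $N$ by
\[
 C_N\lambda^{s+(d+1)/2}\big(1+\lambda\big||y|-\tfrac32\big|\big)^{-N}.
\]
The right side of \eqref{torus} is therefore $O(\lambda^{s+(d+1)/2-1/p})$, with a constant that may depend on $\Lambda$. Letting $\lambda\to\infty$ gives $s\geq\frac{d-1}2-\frac dp=s_p-\frac1p$, that is, $\kappa\leq1/p$. \qed

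\end{document}
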